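\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{claim}{Claim}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\Bit}{\{0,1\}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\KT}{KT}
\DeclareMathOperator{\Enc}{Enc}
\newcommand{\MCSP}{\mathrm{MCSP}}
\newcommand{\MKTP}{\mathrm{MKTP}}
\newcommand{\GI}{\mathrm{GI}}
\newcommand{\cc}[1]{\mathsf{#1}}
\newcommand{\NP}{\cc{NP}}
\newcommand{\BPP}{\cc{BPP}}
\newcommand{\ZPP}{\cc{ZPP}}
\newcommand{\SZK}{\cc{SZK}}
\newcommand{\AM}{\cc{AM}}
\newcommand{\coAM}{\cc{coAM}}
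\newcommand{\eps}{\varepsilon}

\title{Minimum KT Complexity, NP-Completeness, \\ and Zero-Error Reductions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The problem $\MKTP$ asks whether a given string has $\KT$-complexity at most a
given threshold. It is the Kolmogorov counterpart of the Minimum Circuit Size
Problem. Allender, Grochow, van Melkebeek, Moore, and Morgan proved that Graph
Isomorphism and several other isomorphism problems lie in $\ZPP^\MKTP$, and
asked whether all of $\SZK$ does. We prove that $\MKTP$ is $\NP$-complete under
randomized polynomial-time mapping reductions without false negatives. Hence
$\ZPP^\MKTP=\ZPP^\NP$, a class that contains $\SZK$ and every isomorphism
problem in $\NP$. The result is unconditional. On strings of length $N$,
hardness holds for every efficiently computable threshold between $N^\eps$ and
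$N-N^\eps$, and for approximating $\KT$ to within an additive $N^{1/2-\eps}$.
The reduction outputs random words of a linear code. Their entropy is known in
advance, and the hardness lies in the time needed to decode one bit from a
description of nearly optimal length.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A useful compression of a string should be short, and should give quick access
to any one bit of the string. The measure $\KT$ of Allender et
al.~\cite{powerk} adds up these two costs: $\KT(y)$ is the least value of
$|d|+T$ over all programs $d$ from which a universal machine can recover each
bit of $y$ in $T$ steps. The Minimum KT Problem ($\MKTP$) is to decide, given
$y$ and $\theta$, whether $\KT(y)\le\theta$. Because $\KT$ is polynomially
related to circuit size, $\MKTP$ has been studied alongside the Minimum Circuit
Size Problem ($\MCSP$)~\cite{kab.cai}. Both belong to $\NP$, and for both it
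has been a long-standing question whether they are $\NP$-hard.

One line of work reduces problems of presumably intermediate complexity to
them. Examples are factoring~\cite{powerk} and, with two-sided error, all of
Statistical Zero Knowledge ($\SZK$)~\cite{adas}. Our starting point is the
theorem of Allender, Grochow, van Melkebeek, Moore, and Morgan~\cite{agmmm}
that Graph Isomorphism ($\GI$) is in $\ZPP^\MKTP$. They extended it to
isomorphism problems that come with a sampler, a complete invariant, and a
suitable entropy estimator, and they left open whether
$\SZK\subseteq\ZPP^\MKTP$.

A second line of work proves $\NP$-hardness for modified problems. These
include versions in which the program is given an auxiliary string for
free~\cite{ilango20,acmtv,liu.pass}, multi-output circuits~\cite{ilo}, partially
specified inputs~\cite{hirahara22}, and circuits with access to a random
oracle~\cite{ilango23}. Hirahara and Ilango~\cite{hi25} proved that $\MCSP$
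itself is $\NP$-hard under quasi-polynomial-time reductions, assuming one
cryptographic hypothesis and two circuit lower bounds. As far as we know,
$\NP\subseteq\BPP^\MKTP$ was not known unconditionally. Even search-to-decision
was understood only in part: Gajulapalli~\cite{gajulapalli} recently gave such
a reduction for $\MKTP$ with a polynomial loss in cost, for a specially
constructed universal machine.

\paragraph{Contributions.}
We show that \emph{every language in $\NP$ has a randomized polynomial-time
mapping reduction to $\MKTP$ that has no false negatives, and has false
positives with exponentially small probability} (Theorem~\ref{thm:main}). The
threshold can be fixed in advance anywhere between $N^\eps$ and $N-N^\eps$,
where $N$ is the length of the string. At threshold $N/2$, say, the reduction
creates an additive gap of $N^{1/2-\eps}$.

This determines the power of zero-error reductions to $\MKTP$ exactly:
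\[
  \ZPP^\MKTP=\ZPP^\NP .
\]
The main theorems of~\cite{agmmm} follow, with their hypotheses replaced by
membership in $\NP$. We also obtain $\SZK\subseteq\ZPP^\MKTP$, a reduction from
$\MCSP$ to $\MKTP$, and an exact search-to-decision reduction for $\MKTP$. None
of this depends on a special choice of universal machine.

\paragraph{Main Idea.}
Like the reduction of~\cite{agmmm}, ours outputs a concatenation $y$ of $t$
independent samples from a flat distribution. There, the entropy $s$ of $y$
depends on the answer, and $t$ is taken so large that the decoding time is
negligible. Estimating entropy is a task in $\AM\cap\coAM$, so it is unlikely
to capture $\NP$. We let the answer affect the other term in $|d|+T$. The
reduction knows $s$ exactly and asks whether $\KT(y)$ exceeds $s$ by more than
about $t$. With high probability no description is much shorter than $s$.
Thus a description within the budget must have both redundancy $O(t)$ and
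decoding time $O(t)$.

Our samples are random words of a linear code $V$. If $V$ has a generator matrix
in which each codeword bit depends on few message bits, then listing the
messages gives a description with no redundancy and a fast decoder. For a
converse, suppose that $V$ has a subcode $W$ of codimension $\kappa$ such that
every word of $V\setminus W$ has relative weight at least $\delta$. We show that
every description of small redundancy then needs $\Omega(\delta\kappa)$ probes,
even if it is nonlinear, is read adaptively, and mixes the $t$ samples. Take a
valid description and free a random $O(1/\kappa)$ fraction of its bits. Valid
descriptions are so dense that the freed bits can usually be reset to give
another valid description, in which most samples have moved to a different
coset of $W$. This changes an $\Omega(\delta)$ fraction of the bits of $y$, and
the decoder for each of these bits must have probed a freed position. The
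details are in the Probe Lemma (Lemma~\ref{lemma:probe}).

It remains to find codes for which it is $\NP$-hard to tell these two
situations apart. We start from a coset $b+C$ of a binary linear code. Its
minimum weight $K$ is $\NP$-hard to approximate to within any polylogarithmic
factor. Consider the vectors
\[
  f(\alpha)\cdot b+c_\alpha ,
\]
where $f$ is a polynomial with a large number $L$ of coefficients, $\alpha$
ranges over a field, and each $c_\alpha$ is arbitrary in the span of $C$.
Replacing $b$ by another element of $b+C$ does not change the set of such tuples
of vectors. The reduction can therefore sample using $b$, while a description
uses a lightest element of the coset. Then only $K$ coordinates require the
expensive evaluation of $f$. To turn this into a saving in \emph{worst-case}
decoding time, we take one copy of the construction per coordinate, and let each
symbol of $V$ combine a different coordinate from each copy. The decoding time
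and the product $\delta\kappa$ both equal $KL$ up to polylogarithmic factors.
This is the Code Lemma (Lemma~\ref{lemma:code}).

\paragraph{Relationship with Earlier Techniques.}
Concatenating samples and comparing $\KT$ with their entropy comes
from~\cite{agmmm}. G\'al and Miltersen~\cite{gal.miltersen} showed that the
distance of a code forces a tradeoff between the redundancy of a data structure
for it and the number of probes. Viola~\cite{viola} related such bounds to the
complexity of sampling, and Lovett and Viola~\cite{lovett.viola} used
hypercontractivity to show that good codes are hard to sample. Our Probe Lemma
is a direct-sum statement in this tradition. The tradeoff
of~\cite{gal.miltersen} loses a factor equal to the redundancy, which we cannot
afford; with $t$ samples we tolerate redundancy $O(t)$ at the loss of only a
constant factor. The hardness of the coset problem follows from the reduction of
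Arora et al.~\cite{abss} and the PCPs of~\cite{moshkovitz.raz,dinur.steurer}.
Gottlieb and Neylon~\cite{gottlieb.neylon} used a problem of the same kind to
show that sparse bases of linear spaces are hard to find.
Remark~\ref{remark:barriers} explains why the known limitations on randomized
reductions do not apply.

\paragraph{Open Problems.}
We do not prove that $\MCSP$ is $\NP$-hard, nor that $\GI\in\ZPP^\MCSP$. Our
argument uses the fact that $\KT$ charges for each bit of the description that
is read. Section~\ref{sec:conclusion} discusses this and other questions.

\section{Preliminaries}
\label{sec:prelim}

Logarithms are to base 2. The \emph{weight} of a vector is its number of
nonzero entries. We first fix the machine model, and then state the two known
results on which the main proof relies.

\subsection{KT Complexity}

We write $U^d$ for a machine $U$ with random access to the string $d$, and set
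$y_i\doteq *$ for $i>|y|$.

\begin{definition}[$\KT$~\cite{powerk}]
A string $d$ \emph{describes $y$ in time $T$} on $U$ if, for all $i\le|y|+1$ and
$\sigma\in\{0,1,*\}$, $U^d(i,\sigma)$ accepts within $T$ steps exactly when
$y_i=\sigma$. The least value of $|d|+T$ over such pairs is $\KT_U(y)$.
\end{definition}

As in~\cite{powerk,agmmm}, we fix a universal machine $U$ with logarithmic
simulation overhead, write $\KT\doteq\KT_U$, and let
$\MKTP\doteq\{(y,\theta):\KT(y)\le\theta\}$. We use only two properties of $U$.
\begin{itemize}
\item[(U1)] In one step, $U$ probes at most one bit of $d$.
\item[(U2)] For every machine $M$ there is a constant $c_M$ such that if $a$
describes $y$ in time $T\ge2$ on $M$, then $\KT(y)\le|a|+c_MT\log T$
(see \cite[Proposition~5]{powerk} and \cite[Section~2.1]{agmmm}).
\end{itemize}
A string $d$ describes at most one string of any given length. Indeed, if it
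describes $y$ in time $T$ and $y'$ in time $T'\ge T$, then $U^d(i,y_i)$ accepts
within $T'$ steps, so $y'_i=y_i$.

\subsection{Decision Forests and Small Sets}

A map $G:\Bit^M\to\Bit^N$ is a \emph{forest of depth $T$} if each output bit is
computed by a decision tree of depth at most $T$. The \emph{density} of a set
$S\subseteq\Bit^M$ is $\mu(S)\doteq|S|/2^M$. To \emph{$p$-resample} a string,
put each position in a set $J$ independently with probability $p$, and replace
the bits in $J$ by independent uniform bits. The following is the Small-Set
Expansion Theorem, a standard consequence of hypercontractivity, stated for
correlation $1-p$.

\begin{proposition}[{\cite[Section~9.5]{odonnell}}]\label{prop:sse}
Let $S\subseteq\Bit^M$ be nonempty and $p\in[0,1]$. If $d$ is uniform in $S$ and
$d'$ is obtained by $p$-resampling $d$, then
$\Pr[d'\in S]\le\mu(S)^{p/(2-p)}\le\mu(S)^{p/2}$.
\end{proposition}

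\subsection{Minimum Weight in a Coset}

A coset $b+C$ of a linear code $C\subseteq\FF_2^m$ is specified by $b$ and a
basis of $C$. Finding the minimum weight of a vector in $b+C$ is the Nearest
Codeword Problem. We need its hardness in the following form, which the Appendix
derives from~\cite{dinur.steurer} by the method of~\cite{abss}.

\begin{lemma}\label{lemma:ncp}
For every $A\in\NP$ there is a deterministic polynomial-time algorithm that maps
every sufficiently long $x$ to a coset $b+C\subseteq\FF_2^m$ and an integer $k$,
with $b\notin C$, $m\ge|x|$, and $1\le k\le m$, such that the minimum weight $K$
of $b+C$ satisfies
\[
  x\in A\;\Rightarrow\;K\le k,
  \qquad\qquad
  x\notin A\;\Rightarrow\;K>k\log^6m .
\]
\end{lemma}

\section{NP-Hardness}
\label{sec:main}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $0<\eps<1/2$, and let $\theta:\NN\to\NN$ be computable in time $\poly(N)$
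and satisfy
\[
  \Lambda(N)\doteq\min\bigl(\theta(N),\,N-\theta(N)\bigr)\ge N^\eps
\]
for all sufficiently large $N$. For every $A\in\NP$ there is a randomized
polynomial-time algorithm that maps every sufficiently long $x$ to a string $y$,
whose length $N\ge|x|$ depends only on $x$, such that:
\begin{itemize}
\item[(a)] If $x\in A$, then $\KT(y)\le\theta(N)$ always.
\item[(b)] If $x\notin A$, then $\KT(y)>\theta(N)+\Lambda(N)^{1/2-\eps}$ except
with probability at most $2^{-2|x|}$.
\end{itemize}
In particular, $\MKTP$ is $\NP$-complete under randomized polynomial-time
mapping reductions without false negatives.
\end{theorem}

The proof rests on two lemmas. The first gives a lower bound on $\KT$ that
exceeds the entropy. It allows padding with random bits and with zeros, which
we use to hit the prescribed threshold.

\begin{lemma}[Probe Lemma]\label{lemma:probe}
Let $W\subsetneq V\subseteq\FF_2^\ell$ be linear codes, let
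$\kappa\doteq\dim V-\dim W$, and suppose that every word of $V\setminus W$ has
weight at least $\delta\ell$. Let $t,r,r'$ be nonnegative integers with
$10\le t\le\delta\kappa/500$. Let $y$ be uniform in
\[
  Y\doteq V^t\times\Bit^r\times\{0^{r'}\},
\]
and let $s\doteq\log|Y|=t\dim V+r$. Then $\Pr[\KT(y)\le s+t]\le2^{-t}$.
\end{lemma}

The second turns a coset into a code on which this lower bound is nearly tight.

\begin{lemma}[Code Lemma]\label{lemma:code}
Given a coset $b+C\subseteq\FF_2^m$ with $b\notin C$ and $m\ge2$, and a power of
two $L\ge m^2$, one can compute in time $\poly(L)$ a basis of a linear code
$V\subseteq\FF_2^\ell$, where $\ell\doteq4m^2L\log(2L)$, with the following
properties. Here $K$ denotes the minimum weight of $b+C$.
\begin{enumerate}
\item \emph{[distance]} There are a subcode $W\subsetneq V$ of codimension
$\kappa$ and a real $\delta$ with $\delta\kappa=KL/4$ such that every word of
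$V\setminus W$ has weight at least $\delta\ell$.
\item \emph{[local encoding]} There are a bijection
$\Enc:\Bit^{\dim V}\to V$ and an advice string of $O(m^2+\log L)$ bits such that
a fixed machine, given random access to the advice and to a message $u$,
computes any requested bit of $\Enc(u)$ with $O(KL\log L)$ probes and in
$O(KL\log^3L)$ steps.
\end{enumerate}
\end{lemma}

The lemma does not claim that the advice can be found efficiently. We now derive
the theorem, and prove the two lemmas in Sections~\ref{sec:probe}
and~\ref{sec:code}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lemma:ncp} to $x$ to obtain $b+C\subseteq\FF_2^m$ and $k$. As
$m\ge|x|$, we may assume that $m$ is large. Set
$N\doteq m^{\lceil5/\eps^2\rceil}$, and abbreviate $\theta\doteq\theta(N)$ and
$\Lambda\doteq\Lambda(N)$. Then $\Lambda\ge m^{5/\eps}\ge m^{10}$. Let $L$ be
the largest power of two with $m^5L^2\le\Lambda$. We have
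\begin{equation}\label{eq:L}
  L\ge\Lambda^{1/2}/m^3\ge\max\bigl(m^2,\;\Lambda^{1/2-\eps}\bigr),
\end{equation}
and both $\log N$ and $\log L$ are $\Theta(\log m)$.

Let $V\subseteq\FF_2^\ell$ be the code from the Code Lemma, and set
\[
  t\doteq2\lceil\log^5m\rceil\,kL,\qquad
  s\doteq\theta-t/2,\qquad
  r\doteq s-t\dim V,\qquad
  r'\doteq N-t\ell-r .
\]
Since $k\le m$, we have $t\le m^2L$ and
$t\ell\le4m^4L^2\log(2L)\le m^5L^2/2\le\Lambda/2$. It follows that
$r\ge\theta-2t\ell\ge0$ and $r'\ge N-\theta-t\ell\ge0$. The reduction is:
\begin{equation}\label{eq:reduction}
\begin{array}{l}
\text{Choose $v_1,\ldots,v_t\in V$ and $\rho\in\Bit^r$ independently and
uniformly.}\\
\text{Output $y\doteq v_1\cdots v_t\,\rho\,0^{r'}$.}
\end{array}
\end{equation}
It runs in polynomial time. The string $y$ has length $N$ and entropy $s$.

\medskip\noindent
{\it Positive Case.} \,
Suppose that $x\in A$, so $K\le k$. Consider any outcome
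of~\eqref{eq:reduction}, and let $u_j\doteq\Enc^{-1}(v_j)$. Form a string $a$
from a self-delimiting list of the parameters, the advice from the Code Lemma,
and the $s$ bits $u_1\cdots u_t\rho$. Then $|a|\le s+O(m^2)$.

Given $i$ and random access to $a$, a fixed machine determines $y_i$ as follows.
It finds the part of $y$ that contains position $i$. If that part is $v_j$, it
runs the local encoder on $u_j$, adding the appropriate offset to each probe. If
it is $\rho$, it looks up the bit. Otherwise $y_i$ is $0$ or $*$, depending on
whether $i\le N$. This takes $O(kL\log^3m)$ steps. By (U2) and $L\ge m^2$,
\[
  \KT(y)\le s+O(kL\log^4m)\le s+t/2=\theta .
\]

\medskip\noindent
{\it Negative Case.} \,
Suppose that $x\notin A$, so $K>k\log^6m$. By the first part of the Code Lemma,
\[
  \frac{\delta\kappa}{500}=\frac{KL}{2000}>\frac{kL\log^6m}{2000}\ge t\ge10 .
\]
The Probe Lemma shows that, except with probability $2^{-t}\le2^{-2|x|}$,
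\[
  \KT(y)>s+t=\theta+t/2\ge\theta+L\ge\theta+\Lambda^{1/2-\eps},
\]
where the last step uses~\eqref{eq:L}.

\medskip
For the final statement, take $\theta(N)=\lfloor N/2\rfloor$, output
$(y,\theta(N))$, and handle the finitely many short inputs by table look-up.
Membership of $\MKTP$ in $\NP$ is standard~\cite{powerk}.
\end{proof}

\begin{remark}
The lower end of the range of thresholds is what one should expect. If
$\theta(N)=N^{o(1)}$, then exhaustive search decides whether
$\KT(y)\le\theta(N)$ in time $2^{N^{o(1)}}$, so hardness would place $\NP$ in
randomized subexponential time.
\end{remark}

\begin{remark}\label{remark:barriers}
Hirahara and Watanabe~\cite{hirahara.watanabe} showed that a language with a
one-query, negligible-error reduction to $\MCSP^O$ for every oracle $O$ lies in
$\AM\cap\coAM$. They measure size as the length of a description for a
particular interpreter (see also \cite[Section~3.3]{hirsch.volkovich}), so
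reading the description is free. When reading is free, the strings
in~\eqref{eq:reduction} have descriptions of length $s+O(m^2)$ in both cases,
and our gap disappears. Their theorem is quoted in \cite[Section~7.2]{agmmm}
with $\MKTP^O$ in place of $\MCSP^O$. That version needs care. Properties (U1)
and (U2) survive when $U$ is given an oracle, so our reduction works for every
$\MKTP^O$. Thus the theorem does not extend to this measure unless
$\NP\subseteq\coAM$. Likewise, the limitations
in~\cite{saks.santhanam,goldberg.kabanets} on reductions to approximating
time-bounded Kolmogorov complexity concern decoders that have time to read their
whole description.
\end{remark}

\section{Decoding Time for Random Codewords}
\label{sec:probe}

In this section we prove the Probe Lemma. A counting argument leaves only
descriptions whose length is close to $s$ and whose decoding time is small. The
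resampling argument from Section~\ref{sec:intro} then deals with those.

\begin{proof}[Proof of Lemma~\ref{lemma:probe}]
Let $N\doteq t\ell+r+r'$. As $V\setminus W$ is nonempty, we have $\delta\le1$,
and hence $\kappa\ge5000$.

\begin{claim}\label{claim:forest}
Let $s-2t\le M\le s+t$, and let $G:\Bit^M\to\Bit^N$ be a forest of depth $3t$.
Then the image of $G$ contains fewer than $2^{s-2t}$ elements of $Y$.
\end{claim}

We first finish the proof using the claim. Suppose that $y\in Y$ is described in
time $T$ by a string of length $M$, where $M+T\le s+t$. Fewer than $2^{s-2t}$
strings $y$ have a description with $M<s-2t$. In all other cases
$s-2t\le M\le s+t$ and $T\le3t$, which leaves at most $(3t+1)^2$ pairs $(M,T)$.
For each pair, define $G:\Bit^M\to\Bit^N$ by letting the $i$-th bit of $G(d)$
indicate whether $U^d(i,1)$ accepts within $T$ steps. By (U1) this is a forest
of depth $3t$. Its image contains every $y\in Y$ that has a description with
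parameters $(M,T)$. By the claim, and because $t\ge10$,
\[
  \Pr[\KT(y)\le s+t]\le\bigl(1+(3t+1)^2\bigr)\,2^{-2t}\le2^{-t}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:forest}]
Suppose otherwise. Choosing one preimage for each element of $Y$ in the image
gives a set $D\subseteq\Bit^M$ that $G$ maps injectively into $Y$, with
$|D|\ge2^{s-2t}$. Thus $\mu(D)\ge2^{-3t}$. For $d\in D$ and $j\in[t]$, let
$G_j(d)\in V$ denote the $j$-th block of $\ell$ bits of $G(d)$. Call
$d,d'\in D$ \emph{close} if $G_j(d)-G_j(d')\in W$ for at least $t/2$ indices
$j$.

Let $p\doteq40/\kappa$. Pick $d\in D$ uniformly. Independently, pick
$J\subseteq[M]$ by including each position with probability $p$. Let $Q$ be the
subcube of all strings that agree with $d$ outside $J$.

\medskip\noindent
{\it Many points of $Q$ are in $D$.} \,
For fixed $J$, the subcubes with free positions $J$ partition $\Bit^M$. Those in
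which $D$ has relative density below $\mu(D)/4$ together contain at most $|D|/4$
points of $D$. So, with probability at least $3/4$,
\begin{equation}\label{eq:many}
  |D\cap Q|\ge\tfrac14\cdot2^{-3t}\,|Q| .
\end{equation}

\medskip\noindent
{\it Few of them are close to $d$.} \,
Let $d'$ be uniform in $Q$, so that $d'$ is obtained by $p$-resampling $d$. Fix
$I\subseteq[t]$ with $|I|\ge t/2$, and partition $D$ into classes according to
the tuple of cosets $(G_j(\cdot)+W)_{j\in I}$. Exactly $2^{s-\kappa|I|}$
elements of $Y$ have a given tuple. As $G$ is injective on $D$, every class $S$
satisfies
\[
  \mu(S)\le2^{s-\kappa t/2-M}\le2^{2t-\kappa t/2}\le2^{-\kappa t/4}.
\]
Conditioned on its class, $d$ is uniform in that class. By
Proposition~\ref{prop:sse}, $d'$ lands in the class of $d$ with probability at
most $2^{-p\kappa t/8}=2^{-5t}$. A union bound over the at most $2^t$ sets $I$
shows that the probability that $d'$ is in $D$ and close to $d$ is at most
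$2^{-4t}$. By Markov's inequality, with probability at least $3/4$ over $d$
and~$J$,
\begin{equation}\label{eq:few}
  \bigl|\{d'\in D\cap Q: d'\text{ is close to }d\}\bigr|\le4\cdot2^{-4t}\,|Q| .
\end{equation}

\medskip\noindent
{\it Counting probes.} \,
Let $Z$ be the number of positions among the first $t\ell$ whose decision tree,
on input $d$, probes a position in $J$. Each tree makes at most $3t$ probes on
$d$, and $J$ is independent of $d$, so
\begin{equation}\label{eq:Z}
  \E[Z]\le3tp\cdot t\ell .
\end{equation}
With probability at least $1/2$, both \eqref{eq:many} and \eqref{eq:few} hold.
In that case, since $4\cdot2^{-4t}<\frac14\cdot2^{-3t}$, some $d'\in D\cap Q$ is
not close to $d$. For more than $t/2$ indices $j$, the difference
$G_j(d)-G_j(d')$ then lies in $V\setminus W$. Hence $G(d)$ and $G(d')$ differ in
at least $\delta t\ell/2$ of the first $t\ell$ positions. A tree that avoids $J$
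on input $d$ gives the same output on $d'$, so $Z\ge\delta t\ell/2$.

Therefore $\E[Z]\ge\delta t\ell/4$. Together with~\eqref{eq:Z} this gives
$t\ge\delta/(12p)=\delta\kappa/480$, which contradicts $t\le\delta\kappa/500$.
\end{proof}

\section{From Cosets to Codes}
\label{sec:code}

We now construct the code $V$. Each element of the coset gives an encoder for
the same code, and a lighter element gives a faster encoder.

\begin{proof}[Proof of Lemma~\ref{lemma:code}]
Let $w\doteq\log(2L)$, and let $\FF$ be the field with $2^w=2L$ elements. We
identify $\FF$ with $\FF_2^w$ using an irreducible polynomial of degree $w$,
found by exhaustive search. Let $P$ consist of the lexicographically first $2m$
elements of $\FF$. Let $B\in\FF_2^{m\times c}$ be a matrix whose columns are a
basis of $C$. We index the coordinates of $v\in\FF^m$ as $v[0],\ldots,v[m-1]$.

A \emph{message} $(f,z)$ consists of
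\begin{itemize}
\item a polynomial $f_j\in\FF[X]$ of degree less than $L$ for each $j\in\ZZ_m$,
given by its coefficients, and
\item a vector $z_{j,\alpha}\in\FF^c$ for each $j\in\ZZ_m$ and $\alpha\in\FF$.
\end{itemize}
For $e\in b+C$, define vectors $v_{j,\alpha}\in\FF^m$ and, for $i\in\ZZ_m$,
polynomials $g_{i,\alpha}\in\FF[X]$ by
\begin{equation}\label{eq:code}
  v_{j,\alpha}\doteq f_j(\alpha)\,e+Bz_{j,\alpha},
  \qquad\qquad
  g_{i,\alpha}(X)\doteq\sum_{q=0}^{m-1}v_{i+q,\alpha}[q]\;X^q ,
\end{equation}
where $i+q$ is taken modulo $m$. Let $\Enc_e(f,z)$ be the list of the values
$g_{i,\alpha}(\beta)$ over all $(i,\alpha,\beta)\in\ZZ_m\times\FF\times P$. It
has $m\cdot2L\cdot2m\cdot w=\ell$ bits, and it is an $\FF_2$-linear function of
the message. We let $V$ be the image of $\Enc_b$.

The map $\Enc_e$ is injective. The values on $P$ determine each $g_{i,\alpha}$,
as its degree is less than $m$. This determines each entry $v_{j,\alpha}[q]$,
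which is a coefficient of $g_{j-q,\alpha}$. The vector $e$ and the columns of
$B$ are linearly independent over $\FF_2$, and therefore over $\FF$, so
$v_{j,\alpha}$ determines $f_j(\alpha)$ and $z_{j,\alpha}$. Finally, the values
of $f_j$ on $\FF$ determine $f_j$. In particular, encoding the unit messages
with $\Enc_b$ yields a basis of $V$ in time $\poly(L)$.

The image of $\Enc_e$ does not depend on $e$. If $e=b+B\xi$, then
$\Enc_e(f,z)=\Enc_b(f,z')$ for $z'_{j,\alpha}\doteq z_{j,\alpha}+f_j(\alpha)\xi$,
and $(f,z)\mapsto(f,z')$ permutes the messages. Thus every $\Enc_e$ is a
bijection from the messages onto $V$.

\medskip\noindent
{\it Distance.} \,
Let $W$ consist of the words $\Enc_b(0,z)$. By injectivity, its codimension in
$V$ is $\kappa\doteq mLw$. A word of $V\setminus W$ has the form $\Enc_b(f,z)$
with $f_j\ne0$ for some $j$; fix such a $j$. There are at least $L$ points
$\alpha\in\FF$ with $f_j(\alpha)\ne0$. For each of them choose an
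$\FF_2$-linear map $\lambda:\FF\to\FF_2$ with $\lambda(f_j(\alpha))=1$. Since
$b$ and $B$ have entries in $\FF_2$, applying $\lambda$ to each coordinate gives
\[
  \lambda(v_{j,\alpha})=b+B\,\lambda(z_{j,\alpha})\in b+C .
\]
Hence $v_{j,\alpha}[q]\ne0$ for at least $K$ indices $q$. For each such $q$, the
polynomial $g_{j-q,\alpha}$ is nonzero and has degree less than $m$, so it is
nonzero at $m$ or more points of $P$. Distinct pairs $(\alpha,q)$ give distinct
indices $(j-q,\alpha)$. The word therefore has at least $LKm$ nonzero symbols,
and at least as many nonzero bits. We take
\[
  \delta\doteq\frac{LKm}{\ell}=\frac{K}{4mw},
  \qquad\text{so that}\qquad \delta\kappa=\frac{KL}{4}.
\]

\medskip\noindent
{\it Local Encoding.} \,
Let $e\in b+C$ have weight $K$, and set $\Enc\doteq\Enc_e$. The advice consists
of $m$, $c$, $L$, the irreducible polynomial, $B$, and $e$. To compute a bit of
$g_{i,\alpha}(\beta)$, the machine accumulates the sum
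\[
  g_{i,\alpha}(\beta)=\sum_{q=0}^{m-1}\beta^q
  \Bigl(e[q]\,f_{i+q}(\alpha)+(Bz_{i+q,\alpha})[q]\Bigr).
\]
It evaluates $f_{i+q}(\alpha)$, by Horner's rule, only for the $K$ indices $q$
with $e[q]=1$. In total it performs $O(KL+m^2)=O(KL)$ field operations and
look-ups of field elements or advice bits. It keeps a constant number of
registers of $O(\log L)$ bits. Each operation or look-up, including the address
arithmetic, takes $O(\log L)$ probes and $O(\log^3L)$ steps on a multitape
Turing machine.
\end{proof}

\section{Consequences}
\label{sec:consequences}

\paragraph{Zero-Sided Error.}
As for $\GI$ in~\cite{agmmm}, self-reducibility removes the false positives.

\begin{corollary}\label{cor:zpp}
$\ZPP^\MKTP=\ZPP^\NP$. Moreover, every $\NP$ search problem can be solved with
zero error in expected polynomial time with an oracle for $\MKTP$.
\end{corollary}

\begin{proof}
Let $\varphi$ be a Boolean formula on $n$ variables. Theorem~\ref{thm:main} and
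repetition give an oracle test that never rejects a satisfiable formula, and
accepts an unsatisfiable one with probability at most $1/(2n+2)$. If the test
rejects $\varphi$, report that $\varphi$ is unsatisfiable. Otherwise assign the
variables in turn, choosing 0 unless the test rejects the resulting formula, and
1 if it does. Output the final assignment if it satisfies $\varphi$, and start
over if not.

Every output is correct. A round makes at most $n+1$ tests, and it produces an
output if none of them errs, which happens with probability at least $1/2$. This
solves the search version of satisfiability, and hence every $\NP$ search
problem. Using it to answer oracle queries gives $\ZPP^\NP\subseteq\ZPP^\MKTP$.
The converse holds because $\MKTP\in\NP$.
\end{proof}

\paragraph{Isomorphism Problems.}
In the framework of~\cite{agmmm}, an instance specifies a group $H$ acting on a
universe and two objects $\omega_0,\omega_1$. The question is whether
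$h(\omega_0)=\omega_1$ for some $h\in H$. Theorem~2 of~\cite{agmmm} places the
problem in $\ZPP^\MKTP$ under three conditions: (1) $H$ is efficiently samplable
and the action is computable in $\ZPP$; (2) the objects have a complete
invariant $\nu$ computable in $\ZPP$; and (3) the logarithm of the orbit size
has a suitable overestimator.

\begin{corollary}
Every isomorphism problem in $\NP$ is in $\ZPP^\MKTP$. In particular,
condition~(3) can be dropped from \cite[Theorem~2]{agmmm}.
\end{corollary}

\begin{proof}
The first statement is a special case of Corollary~\ref{cor:zpp}. Conditions (1)
and (2) put the problem in $\NP$. The samplers of~\cite{agmmm} have
multiplicative error, so they reach every element of $H$. A witness consists of
a seed for $h$, together with coin flips on which the zero-error computations of
$\nu(h(\omega_0))$ and $\nu(\omega_1)$ finish and return equal values.
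\end{proof}

\paragraph{Statistical Zero Knowledge.}
The next corollary answers the question in \cite[Section~7.2]{agmmm}.

\begin{corollary}
$\SZK\subseteq\AM\cap\coAM\subseteq\ZPP^\MKTP$, also for promise problems.
\end{corollary}

\begin{proof}
The first inclusion is due to Fortnow~\cite{fortnow} and to Aiello and
H{\aa}stad~\cite{aiello.hastad}. For the second, we recall the standard
$\ZPP^\NP$ algorithm. Take two-message public-coin protocols with perfect
completeness~\cite{fgmsz} for the problem and for its complement. Pick Arthur's
message in each, and ask the $\NP$ oracle whether Merlin has an accepting reply.
If he has none in one of the protocols, then the assertion of that protocol is
false, which determines the answer. On inputs that satisfy the promise, this
happens with probability at least $1/2$. Now apply Corollary~\ref{cor:zpp}.
\end{proof}

\paragraph{Minimization Problems.}
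Section~7.1 of~\cite{agmmm} points out the lack of reductions between $\MCSP$,
$\MKTP$, and their variants. All these problems are in $\NP$, so
Theorem~\ref{thm:main} and Corollary~\ref{cor:zpp} give the following at once.

\begin{corollary}
$\MCSP$ reduces to $\MKTP$ by a randomized polynomial-time mapping reduction
without false negatives. The versions of $\MKTP$ for any two universal machines
satisfying (U1) and (U2) are equivalent under such reductions. With an oracle
for $\MKTP$ one can find a description of minimum $\KT$ cost for a given string,
and a circuit of minimum size for a given truth-table, with zero error in
expected polynomial time.
\end{corollary}

Compared with the reductions to $\MKTP$ in~\cite{gajulapalli}, the last part
needs neither a polynomial loss nor a special machine.

\paragraph{Deterministic Reductions.}
The randomness can be replaced by advice, or removed under a standard
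hypothesis.

\begin{corollary}
$\MKTP$ is $\NP$-complete under mapping reductions computable by polynomial-size
circuits. If some language in $\cc{E}$ requires nondeterministic circuits of
size $2^{\Omega(n)}$ at all large lengths $n$, then $\MKTP$ is $\NP$-complete
under deterministic polynomial-time nonadaptive reductions.
\end{corollary}

\begin{proof}
The error in Theorem~\ref{thm:main} is at most $2^{-2n}$ on inputs of length
$n$, so one sequence of coin flips works for all of them. This gives the first
part. Under the hypothesis of the second part, one can compute in time
$\poly(S)$ a set of strings that meets every set of density at least $1/2$
recognized by a co-nondeterministic circuit of size $S$~\cite{mv}. For
$x\notin A$, the coin flips that lead to $\KT(y)>\theta(N)$ form such a set with
$S=\poly(|x|)$. For $x\in A$ there are no such coin flips. Run the reduction on
every string in the hitting set, and accept if all queries are answered
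positively.
\end{proof}

\begin{remark}
An unconditional deterministic mapping reduction would separate $\cc{EXP}$ from
$\ZPP$, by the argument that Murray and Williams~\cite{murray.williams} gave for
$\MCSP$. Suppose that $\cc{EXP}=\ZPP$, and apply the reduction to the
exponentially padded version of an instance $x$ of a language in $\cc{NEXP}$.
Since $\cc{EXP}\subseteq\cc{P}/\mathrm{poly}$, the resulting string has
$\KT$-complexity $\poly(|x|)$, which can then be computed in exponential time.
So $\cc{NEXP}=\cc{EXP}\subseteq\NP$, contrary to the nondeterministic time
hierarchy.
\end{remark}

\section{Future Directions}
\label{sec:conclusion}

\subsection{Circuit Size}

The main question that remains is whether Theorem~\ref{thm:main} has a
counterpart for $\MCSP$. Our proof meets two obstacles. The first was already
noted in~\cite{agmmm}: the known upper and lower bounds on the circuit size
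needed to store $s$ bits agree only to inverse-polylogarithmic relative
precision, whereas we need inverse-polynomial precision. The second is that a
circuit may use all of its gates on every input at no extra charge, so a lower
bound on probes does not give a lower bound on size.

\subsection{Larger Gaps and Thresholds}

Can the gap $N^{1/2-\eps}$ be raised to $N^{1-\eps}$, or to a constant factor?
For linear codes, a probe bound that goes past $\sqrt N$ would imply new
rigidity beyond the classical explicit bounds. Suppose that an $N\times s$
generator matrix is the sum of a matrix of rank $t$ and a matrix with $t$
nonzero entries per row. Then the code is the image of a forest of depth $2t$ on
a subset of $\Bit^{s+t}$. One would have to exclude such a decomposition for
$t=N^{1/2+\eps}$, whereas the classical bounds~\cite{friedman} exclude only
about $(N/t)\log(N/t)$ entries per row.

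Our thresholds also stop at $N-N^\eps$. We do not know whether $\NP$ reduces to
the set $\{y:\KT(y)\ge|y|\}$ of $\KT$-random strings.

\appendix

\section*{Appendix: A Polylogarithmic Gap for Coset Weight}

Here we derive Lemma~\ref{lemma:ncp}. The argument is that of~\cite{abss},
applied to a later PCP.

An instance of \emph{Label Cover} consists of a bipartite multigraph with a
probability distribution on its edges, an alphabet $\Sigma$, and a partial
function $\pi:\Sigma\to\Sigma$ for each edge $(u,v)$. A labeling of the vertices
satisfies the edge if $\pi$ maps the label of $u$ to the label of $v$. The
\emph{value} of the instance is the maximum, over all labelings, of the
probability that a random edge is satisfied.

\begin{proposition}[{\cite[Corollary~1.4]{dinur.steurer}, building
on~\cite{moshkovitz.raz}}]\label{prop:lc}
For every constant $c>0$ and every $A\in\NP$ there is a polynomial-time map from
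strings $x$ to Label Cover instances of size $n\ge|x|$, with alphabet size at
most $n$, such that the value is $1$ if $x\in A$ and at most $1/\log^cn$ if
$x\notin A$.
\end{proposition}

\begin{proof}[Proof of Lemma~\ref{lemma:ncp}]
Apply Proposition~\ref{prop:lc} with $c=7$. Let $\gamma(v)$ be the probability
that a random edge is incident to the vertex $v$, so $\sum_v\gamma(v)=2$.
Discard edges and vertices of probability zero. Introduce a variable
$X_{v,\sigma}$ over $\FF_2$ for each vertex $v$ and label $\sigma$, subject to
\begin{align*}
  \sum_{\sigma\in\Sigma}X_{v,\sigma}&=1
    &&\text{for each vertex $v$,}\\
  \sum_{\sigma:\,\pi(\sigma)=\tau}X_{u,\sigma}&=X_{v,\tau}
    &&\text{for each edge $(u,v)$ with function $\pi$, and each $\tau\in\Sigma$.}
\end{align*}
Write a solution as a vector in which $X_{v,\sigma}$ is repeated
$\lceil n\gamma(v)\rceil$ times. Let $k\doteq\sum_v\lceil n\gamma(v)\rceil$, so
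$2n\le k\le3n$. The vectors have length $m\doteq k|\Sigma|$, and
$|x|\le m\le3n^2$.

If $x\in A$, then the indicator of a labeling that satisfies every edge is a
solution of weight $k$. So if the system is inconsistent, then $x\notin A$, and
we output the coset $\{1^m\}$ with the integer $1$ in place of $k$. Otherwise
the solutions form a coset $b+C$, which Gaussian elimination finds. It does not
contain $0$, by the first set of equations.

It remains to show that a solution of weight at most $k\log^6m$ implies
$x\in A$. Given such a solution, let $S_v\doteq\{\sigma:X_{v,\sigma}=1\}$. Each
$S_v$ is nonempty. For a random edge $(u,v)$ we have
\[
  \E\bigl[|S_u|\bigr]\le\sum_v\gamma(v)\,|S_v|\le\frac{k\log^6m}{n}\le3\log^6m .
\]
Label each vertex $v$ independently with a uniform element of $S_v$. For every
edge $(u,v)$ and every $\tau\in S_v$, the second set of equations provides some
$\sigma\in S_u$ with $\pi(\sigma)=\tau$. The edge is therefore satisfied with
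probability at least $1/|S_u|$. By convexity, the value of the instance is at
least $1/(3\log^6m)$. For large $n$ this exceeds $1/\log^7n$, so $x\in A$.
\end{proof}

\end{document}
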